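\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.3cm]{geometry}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\E{\mathcal E}
\def\Rel{\mathcal R}
\def\eb{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Super-quintic wave equation]{Attractors for damped wave equations with super-quintic growth in bounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the weakly damped wave equation in an arbitrary smooth bounded domain of $\R^3$, with Dirichlet conditions and a nonlinearity growing faster than $u^5$. For the growth $u^5\log^\alpha(2+u^2)$, $\alpha<1/2$, we prove that strong solutions are global and that all energy solutions are attracted, in the norm of $H^1_0\times L^2$, by a finite-dimensional attractor bounded in $H^2\times H^1$. Such an attractor also exists for $|u|^{p-1}u$ with $5<p\le5+\eb_0$, where $\eb_0>0$ depends on the domain, the damping and the force, but not on the initial data.
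\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{s1}
Let $\Omega\subset\R^3$ be a smooth bounded domain, $\gamma>0$ and $g\in L^2(\Omega)$. This paper concerns the problem
\begin{equation}\label{eq}
u_{tt}+\gamma u_t-\Delta u+f(u)=g,\qquad u|_{\partial\Omega}=0.
\end{equation}
We write $\xi_u=(u,u_t)$, $F(s)=\int_0^sf$ and
\[
\E=H^1_0\times L^2,\qquad \E_1=(H^2\cap H^1_0)\times H^1_0,\qquad
E(\xi_u)=\tfrac12\|\xi_u\|_\E^2+(F(u),1)-(g,u).
\]
Here $(\cdot,\cdot)$ and $\|\cdot\|$ are the inner product and norm of $L^2$, and $\|\xi_u\|_\E^2=\|\nabla u\|^2+\|u_t\|^2$.

The classical theory of attractors for \eqref{eq} covers nonlinearities of at most cubic growth \cite{BV}. Strichartz estimates in domains \cite{BLP,BSS} extended global well-posedness to quintic growth. Kalantarov, Savostianov and Zelik \cite[Theorem 1.1]{KSZ} then showed that the Shatah--Struwe solutions of the quintic equation have a global attractor in $\E$ which is bounded in $\E_1$. Later work treats non-autonomous forces on the torus \cite{SZ}, infinite energy solutions \cite{MSSZ}, stronger topologies \cite{YTZ} and nonlinear damping \cite{LMZ}, always with at most quintic growth. For faster growth, Zelik \cite{Z} constructed a trajectory attractor in the weak topology and proved that it is regular if the coefficient of $u_{tt}$ is small enough.

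Beyond quintic growth, even the global existence of strong solutions is delicate. For the undamped equation in $\R^3$, Tao \cite{T2} proved it for $u^5\log(2+u^2)$ and radial data; see \cite{Sh,BD} for extensions, which also assume symmetry. Without symmetry, Roy \cite{Roy} treated $u^5(\log\log(10+u^2))^c$, $c<8/225$. Colombo and Haffter \cite{CH} treated powers $5+\delta$, with $\delta$ depending on a higher norm of the initial data. These proofs use the dispersion of free waves in $\R^3$. In a domain, reflected waves may focus again. The recent large data theory of Lafontaine and Laurent \cite{LL} for the quintic equation outside obstacles excludes this by a geometric assumption.

Our aim is to carry the theorem of \cite{KSZ} past quintic growth, with no condition on the shape of $\Omega$ or the size of $\gamma$. We assume throughout that $f\in C^2(\R)$, $f(0)=0$ and, for some $K\ge1$,
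\begin{equation}\label{F1}
|f''(s)|\le K(1+|s|^{7/2}),\qquad f'(s)\ge-K,\qquad F(s)\ge-K,\qquad sf(s)-4F(s)\ge-K.
\end{equation}
The essential growth restriction is
\begin{equation}\label{F2}
|f'(s)|\le K(1+s^4)\log^\alpha(e+|s|),\qquad 0\le\alpha<\tfrac12.
\end{equation}
Both hold for $f(u)=u^5\log^\alpha(2+u^2)$. A solution is \emph{strong} if $\xi_u$ is continuous with values in $\E_1$. \emph{Energy solutions} are weak solutions satisfying an energy inequality (Definition \ref{Def}). They exist for all data of finite energy.

\begin{theorem}\label{Th1}
Let $f$ satisfy \eqref{F1} and \eqref{F2}.

{\rm1.} For all data in $\E_1$, problem \eqref{eq} has a unique global strong solution. These solutions are bounded in $\E_1$ uniformly in time, and have an absorbing ball in $\E_1$.

{\rm2.} There is a set $\mathcal A$ which is bounded in $\E_1$, and compact and of finite fractal dimension in $\E$, with the following properties. Exactly one energy solution starts at each point of $\mathcal A$, and $\mathcal A$ is strictly invariant under the semigroup so defined. For every $E_0$,
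\[
\lim_{t\to\infty}\ \sup_u\ \dist_\E(\xi_u(t),\mathcal A)=0,
\]
where $u$ runs over all energy solutions with $E(\xi_u(0))\le E_0$.
\end{theorem}

\begin{theorem}\label{Th2}
There is $M=M(\Omega,\gamma,\|g\|,K,\alpha)$ such that assertion {\rm2} of Theorem \ref{Th1} holds whenever $f$ satisfies \eqref{F1} on $\R$ and \eqref{F2} for $|s|\le M$. In particular, it holds for
\[
f(u)=|u|^{p-1}u,\qquad 5\le p\le5+\eb_0,\qquad \eb_0=\eb_0(\Omega,\gamma,\|g\|)>0.
\]
\end{theorem}

The hypotheses of \cite[Theorem 1.1]{KSZ} imply \eqref{F1} and \eqref{F2} with $\alpha=0$, and Shatah--Struwe solutions are energy solutions. Thus that theorem is a special case of Theorem \ref{Th1}. We do not reach the exponent $\alpha=1$ of Tao's equation, and we do not prove uniqueness for data outside $\E_1$; see Remark \ref{Rem}.

The main step is an a priori bound in $\E_1$. We extend $u$ by zero and apply the Kirchhoff formula of the whole space, so that the boundary becomes a source with density $\partial_nu\in L^2$. A concentration of $u$ is then caused either by an earlier concentration nearby or by this source. A Morawetz estimate limits the number of scales that a chain of concentrations can cross. By the Plancherel theorem, the source is weak in some long range of time frequencies. No concentration can cross this range, whatever the behaviour of the reflected rays.

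Several ingredients are borrowed. The Kirchhoff formula was combined with flux estimates by Struwe \cite{St1} and Grillakis \cite{Gr}. The Morawetz identity is the one in \cite{SS}; its use over many scales follows \cite{BG,T1}. The bound for $\partial_nu$ is a key tool of \cite{BLP}. To pass from strong to energy solutions we use the relative energy, as in \cite{St2}, and an auxiliary equation from \cite{Z}.

Section \ref{s2} recalls the linear estimates and introduces energy solutions. Section \ref{s3} collects multiplier estimates for strong solutions. Global solvability is proved in Section \ref{s4}, and the attractor is constructed in Section \ref{s5}.

\section{Preliminaries: linear estimates and classes of solutions}\label{s2}
All constants may depend on $\Omega,\gamma,\|g\|,K,\alpha$, but not otherwise on $f$. The letter $Q$ denotes increasing functions with the same dependence. Differential inequalities are understood in integrated form.

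We use the following case of the theorem of Blair, Smith and Sogge \cite{BSS}.

\begin{proposition}\label{BSS}
Let $3<q\le4$, $r<\infty$, $\frac3q+\frac2r\le1$ and $s=\frac32-\frac1q-\frac3r$. Then solutions of $v_{tt}=\Delta v$ in $\Omega$ with Dirichlet conditions satisfy
\[
\|v\|_{L^q(0,T;L^r)}\le C_T\big(\|(-\Delta)^{s/2}v(0)\|+\|(-\Delta)^{(s-1)/2}v_t(0)\|\big).
\]
\end{proposition}

For the Dirichlet problem $v_{tt}+\gamma v_t-\Delta v=G$, the usual energy estimate and the case $(q,r)=(4,12)$ give, with some $\beta_0>0$,
\begin{gather}
\|\xi_v(t)\|_\E\le Ce^{-\beta_0t}\|\xi_v(0)\|_\E+C\int_0^te^{-\beta_0(t-s)}\|G(s)\|\,ds,\label{lin}\\
\|v\|_{L^4(0,t;L^{12})}\le C\big(\|\xi_v(0)\|_\E+\|G\|_{L^1(0,t;L^2)}\big),\qquad t\le1.\label{str}
\end{gather}

The map $f:H^2\cap H^1_0\to H^1_0$ is locally Lipschitz. Hence, after subtracting $(-\Delta)^{-1}g$, one sees that strong solutions exist locally, are unique, and continue as long as their $\E_1$-norm is bounded.

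Put $f_K(s)=f(s)+Ks$ and $F_K(s)=F(s)+Ks^2/2$. Then $F_K$ is convex, and multiplication by $-\Delta v$ gives
\begin{equation}\label{ell}
\|\Delta v\|\le\|-\Delta v+f_K(v)\|,\qquad v\in H^2\cap H^1_0.
\end{equation}
The equation $-\Delta v+f_K(v)=h$ is solvable in $H^2\cap H_0^1$ for every $h\in L^2$: truncate $f_K$ outside a large interval and use \eqref{ell} and $H^2\subset L^\infty$.

\begin{definition}\label{Def}
A distributional solution $u$ of \eqref{eq} on $t\ge0$ is an \emph{energy solution} if $\xi_u$ is weakly continuous in $\E$ and there is a measurable function $D\ge0$ with $D(0)=0$ such that $H(t):=E(\xi_u(t))+D(t)$ is finite and
\begin{equation}\label{en}
H(t)+\gamma\int_s^t\big(\|u_t\|^2+D\big)\,dt'\le H(s),\qquad 0\le s\le t.
\end{equation}
\end{definition}

The defect $D$ records the energy that may be lost in a weak limit. Solutions satisfying the energy equality are energy solutions with $D=0$.

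By \eqref{F1}, $f(u)$ is locally bounded in time with values in $L^{12/11}$. Mollifying in time, we may therefore test the equation on finite intervals with any function in $L^\infty(H^1_0)\cap W^{1,\infty}(L^2)\cap L^1(L^{12})$. Test it with $u$ truncated at the levels $\pm k$, and use monotone convergence for the term with $f_K$. This shows that $uf(u)$ is locally integrable in time and space up to the boundary, and
\begin{equation}\label{vir}
\frac d{dt}\Big[(u_t,u)+\frac\gamma2\|u\|^2\Big]=\|u_t\|^2-\|\nabla u\|^2-(f(u),u)+(g,u).
\end{equation}
This argument does not use \eqref{en}.

\begin{proposition}\label{Pex}
Let \eqref{F1} hold. Every $\xi_0\in\E$ with $E(\xi_0)<\infty$ is the initial value of an energy solution. There is a constant $H_*$, and for each $E_0$ a time $t_0=t_0(E_0)$, such that all energy solutions with $E(\xi_u(0))\le E_0$ satisfy
\begin{equation}\label{abs}
H(t)\le H_*\quad(t\ge t_0),\qquad\int_{t_0}^\infty\|u_t\|^2\,dt\le H_*.
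\end{equation}
\end{proposition}
\begin{proof}
Choose finite sums of Dirichlet eigenfunctions $\xi_N\to\xi_0$ with $E(\xi_N)\to E(\xi_0)$. For the first component, this is done by truncating, approximating by uniformly bounded test functions, and projecting. Let $u_N$ be the Galerkin solutions. Along a subsequence, $\xi_{u_N}(t)\rightharpoonup\xi_u(t)$ in $\E$ for every $t$, where $u$ solves \eqref{eq}, and the equi-Lipschitz functions $E(\xi_{u_N}(t))$ converge to some $H(t)$. By lower semicontinuity, $D:=H-E(\xi_u)\ge0$, and $D(0)=0$.

Fix $s<t$. Along a further subsequence, let $d_1,\dots,d_4$ be the limits of the integrals over $(s,t)\times\Omega$ of $|\partial_tu_N|^2$, $|\nabla u_N|^2$, $F(u_N)$, $u_Nf(u_N)$, minus the same integrals for $u$. Lower semicontinuity gives $d_2,d_3\ge0$, and Fatou's lemma with \eqref{F1} gives $d_4\ge4d_3$. Identity \eqref{vir} for $u_N$ and for $u$ gives $d_1=d_2+d_4$. Hence
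\[
\int_s^tD\,dt'=\tfrac12d_1+\tfrac12d_2+d_3\le d_1.
\]
Since $H(s)-H(t)=\gamma\int_s^t\|u_t\|^2dt'+\gamma d_1$, we obtain \eqref{en}.

For any energy solution, add to \eqref{en} a small multiple $\kappa$ of \eqref{vir}. By \eqref{F1}, $\Phi=H+\kappa[(u_t,u)+\frac\gamma2\|u\|^2]$ satisfies $\Phi'+c\Phi\le C$ with $c>0$. This gives the first bound in \eqref{abs}. The second follows from \eqref{en}, since $H$ is bounded below.
\end{proof}

\section{Properties of strong solutions}\label{s3}
In this section and the next, $f$ satisfies \eqref{F1} and $u$ is a strong solution on $[0,T]$. Constants may also depend on upper bounds for $T$ and $E(\xi_u(0))$, but not on any $\E_1$-norm. Thus $\|\xi_u(t)\|_\E+\|F(u(t))\|_{L^1}\le C$. We extend $u$ and $g$ by zero outside $\Omega$ and put
\[
\Sigma(t,x,h)=\big\{(s,y)\in[0,T]\times\R^3:\ \big||s-t|-|y-x|\big|\le h\big\}.
\]
The integrations by parts below are justified because $u\in H^2((0,T)\times\Omega)$.

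\begin{lemma}\label{Lflux}
We have $\|\partial_nu\|_{L^2((0,T)\times\partial\Omega)}\le C$. For every $1$-Lipschitz function $\tau:\R^3\to[0,T]$, the function $u(\tau(x),x)$ has norm at most $C$ in $H^1_0(\Omega)$. Consequently,
\begin{equation}\label{flux}
\iint_{\Sigma(t,x,h)}(u^6+u^2+g^2)\,dy\,ds\le Ch.
\end{equation}
\end{lemma}
\begin{proof}
Multiply \eqref{eq} by $Z\cdot\nabla u$, where $Z$ is a smooth field equal to the outer normal on $\partial\Omega$. The boundary term is $-\frac12\iint|\partial_nu|^2$, and all other terms are bounded by the energy.

Next multiply by $u_t$ and integrate over $0<t<\tau(x)$. The integrand on the graph of $\tau$ is
\[
\tfrac12(u_t^2+|\nabla u|^2)+u_t\nabla u\cdot\nabla\tau+F(u)\ge\tfrac12|\nabla u+u_t\nabla\tau|^2-K,
\]
which gives the second claim. Finally, $\Sigma(t,x,h)$ is covered by the graphs $s=t\pm(|y-x|+\rho)$, $|\rho|\le h$. Truncate them to $[0,T]$, apply the Sobolev inequality on each, and integrate in $\rho$.
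\end{proof}

Fix a radial function $0\le\varphi\in C_0^\infty(B(0,1))$ with $\int\varphi=1$, and let $\varphi_\ell(x)=\ell^{-3}\varphi(x/\ell)$. The last inequality of the next lemma is a local form of the refined Sobolev inequality, proved by Hedberg's method \cite{He}.

\begin{lemma}\label{Lsob}
Let $v\in H^1(\R^3)$, $B=B(x_0,r)$, and let $\nabla_\omega$ be the part of the gradient orthogonal to $x-x_0$. With constants depending only on a bound for $\|\nabla v\|$,
\begin{gather}
\int_{\partial B}v^4\,dS\le C\|v\|_{L^6(B)}^3,\label{s-a}\\
\|v\|_{L^6(B)}^3\le C\int_B\Big(|\nabla_\omega v|^2+\frac{v^2}{|x-x_0|^2}\Big)dx,\label{s-b}\\
\|v\|_{L^6(B)}^{3/2}\le C\sup\big\{\ell^{1/2}|v*\varphi_\ell(x)|:\ B(x,\ell)\subset B\big\}.\label{s-c}
\end{gather}
\end{lemma}
\begin{proof}
Let $x_0=0$. For \eqref{s-a}, integrate $\dv(v^4x/|x|)$ over $B$ and use the Cauchy--Schwarz and Hardy inequalities. For \eqref{s-b}, apply the inequality $\|w\|_{L^6(S^2)}^6\le C\|w\|_{H^1(S^2)}^2\|w\|^4_{L^4(S^2)}$ on each sphere $|x|=\rho$. It bounds $\int_Bv^6$ by the right-hand side of \eqref{s-b} times $\sup_{\rho\le r}\int_{|x|=\rho}v^4dS$. Now use \eqref{s-a}.

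Let $m$ be the supremum in \eqref{s-c}, and let $G$ be the Hardy--Littlewood maximal function of $|\nabla v|$. For $x\in B$ and $\ell\le r$, the homothety with centre $x$ and ratio $\ell/r$ maps $B$ onto a ball $B(x',\ell)\subset B$. Integrating $\nabla v$ along the rays from $x$, we get $|v(x)-v*\varphi_\ell(x')|\le C\ell G(x)$ for almost every $x$. Thus $|v(x)|\le m\ell^{-1/2}+C\ell G(x)$ for all $\ell\le r$. Optimizing in $\ell$ gives $v^6\le C(m^4G^2+m^6r^{-3})$. Since $\|G\|\le C$ and $m\le C\|v\|_{L^6}\le C$, we obtain $\int_Bv^6\le Cm^4$.
\end{proof}

\begin{lemma}\label{Lcone}
Let $\bar t\in[0,T]$, $x_0\in\R^3$, $0<r_0\le1$, $\tau=\bar t+r_0$ and $\mathcal D_t=B(x_0,\tau-t)$. Let $t_1,t_2,\dots\in[0,\bar t]$ satisfy $\tau-t_{k+1}\ge2(\tau-t_k)$. Then
\[
\sum_k\|u(t_k)\|^3_{L^6(\mathcal D_{t_k})}\le C.
\]
\end{lemma}
\begin{proof}
For $r_0\le r\le\tau$, the function $v(r,x)=u(\tau-r,x_0+x)$ solves $v_{rr}-\Delta v+f(v)=h$ in $\Omega-x_0$, with $\|h(r)\|\le C$. Put
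\[
e=\tfrac12(v_r^2+|\nabla v|^2)+F(v),\qquad \mathcal L=\tfrac12(v_r^2-|\nabla v|^2)-F(v),\qquad Zv=rv_r+x\cdot\nabla v+v.
\]
Then
\[
hZv=\partial_r\big[re+v_r(x\cdot\nabla v+v)\big]-\dv\big[Zv\,\nabla v+x\mathcal L\big]+vf(v)-4F(v).
\]
Define
\begin{align*}
J(r)&=\int_{|x|<r}\big[re+v_r(x\cdot\nabla v+v)\big]dx+\frac12\int_{|x|=r}v^2dS\\
&=r\int_{|x|<r}\Big[\frac{(Zv)^2}{2r^2}+\frac12\Big(|\nabla v|^2-\frac{(x\cdot\nabla v)^2}{r^2}\Big)+\frac{v^2}{r^2}+F(v)\Big]dx.
\end{align*}
The second expression follows by integrating $\dv(xv^2)$ over the ball. It shows that $J(r_0)\le Cr_0$. Together with \eqref{s-b} and Hardy's inequality in $|x|<r/2$, it also shows that
\[
\|v(r)\|^3_{L^6(|x|<r)}\le C\big(r^{-1}J(r)+Cr^3\big).
\]
Let $\bar v(x)=v(|x|,x)$ and $\partial_\rho=\frac x{|x|}\cdot\nabla$. Integration of the identity over the truncated cone gives
\begin{multline*}
J(r)-J(r_0)=\int_{r_0<|x|<r}|x|\Big(\partial_\rho\bar v+\frac{\bar v}{|x|}\Big)^2dx
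+\frac12\int_{r_0}^r\int_{(\partial\Omega-x_0)\cap\{|x|<\rho\}}(x\cdot n)|\partial_nv|^2dS\,d\rho\\
+\int_{r_0}^r\int_{|x|<\rho}\big(hZv-vf(v)+4F(v)\big)dx\,d\rho.
\end{multline*}
The last inner integral is at most $C\rho$. By Lemma \ref{Lflux} and Hardy's inequality, there is therefore a positive measure $\mathfrak m$ on $[r_0,\tau]$, of total mass at most $C$ and with an atom at $r_0$, such that
\[
\|v(r)\|^3_{L^6(|x|<r)}\le\int_{[r_0,r]}\frac\rho r\,d\mathfrak m(\rho).
\]
Sum this over $r_k=\tau-t_k$ and use $\sum_{r_k\ge\rho}\rho/r_k\le2$.
\end{proof}

\section{Global solvability: the logarithmically supercritical case}\label{s4}
Put $X_0=e+\|\xi_u(0)\|_{\E_1}$ and $X=e+\max_{[0,T]}\|\xi_u\|_{\E_1}$, where $e$ is now Euler's number.

\begin{theorem}\label{Thap}
Let $0<\eb<1/10$. There are $\lambda_0$ and $C$ with the following property. If $\lambda\ge\lambda_0$, $\log X\le\lambda^4$ and
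\begin{equation}\label{lam}
|f'(s)|\le\lambda(1+s^4)\qquad\text{for }|s|\le\|u\|_{L^\infty((0,T)\times\Omega)},
\end{equation}
then $\log X\le8\log X_0+C\lambda^{2+5\eb}$.
\end{theorem}

Until the end of its proof we assume the hypotheses of this theorem. Constants may depend on $\eb$ but not on $\lambda$, and $\lambda_0$ is increased whenever needed. Set
\[
\eta_1=\lambda^{-1/2-\eb},\qquad\eta=\eta_1^2,\qquad R=\lambda^8,\qquad A=\lambda^{18},\qquad\ell_0=(\lambda^3X_0)^{-4}.
\]
Let $\sigma=e^{\gamma t/2}\partial_nu$ on $[0,T]\times\partial\Omega$, and $\sigma=0$ at other times. A hat denotes the Fourier transform in time. Define
\[
\Theta(\ell)=\int_\R\frac{(\ell|\zeta|)^{1/2}}{1+\ell|\zeta|}\,\|\hat\sigma(\zeta)\|^2_{L^2(\partial\Omega)}\,d\zeta.
\]
By Lemma \ref{Lflux}, the Plancherel theorem and the form of the weight,
\begin{equation}\label{Theta}
\int_0^\infty\Theta(\ell)\frac{d\ell}\ell\le C,\qquad\Theta(\ell')\le2\Theta(\ell)\quad\text{if }|\log(\ell'/\ell)|\le1.
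\end{equation}

\begin{definition}
A triple $(t,x,\ell)\in[0,T]\times\R^3\times(0,1]$ is a \emph{bubble} of \emph{size} $\ell$ if its \emph{height}
\[
b=b(t,x,\ell):=\ell^{1/2}|u(t)*\varphi_\ell(x)|
\]
is at least $\eta$. It is \emph{tall} if $b\ge\eta_1$. It is \emph{reflected} if both
\begin{equation}\label{refl}
b^2\le C_1\Theta(\ell)\log\lambda\qquad\text{and}\qquad b^2\le C_1\log\lambda\iint_{\Sigma(t,x,2A\ell)\cap(\R\times\partial\Omega)}\sigma^2\,dS\,ds.
\end{equation}
The constant $C_1$ is fixed in the next proof.
\end{definition}

By Agmon's inequality, $\|u\|_{L^\infty}^2\le C\|u\|_{H^1}\|u\|_{H^2}$. Hence every bubble satisfies
\begin{equation}\label{small}
\eta^2\le C\ell\,\|\xi_u(t)\|_{\E_1}.
\end{equation}

\begin{lemma}\label{Lpar}
Let $(t,x,\ell)$ be a bubble of height $b$ and size $\ell\le\ell_0$ which is not reflected. Then there is $t'\in[0,t)$ with $t-t'\le R\ell$ such that the ball $B'=B(x,t+\ell-t')$ satisfies
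\begin{equation}\label{par1}
\|u(t')\|_{L^6(B')}^{3/2}\ge\min\{b,\eta_1\},
\end{equation}
and there is a bubble $(t',x',\ell')$ with $B(x',\ell')\subset B'$ and height at least $\lambda^{\eb/3}\min\{b,\eta_1\}$.
\end{lemma}
\begin{proof}
\emph{Step 1: representation.} In $(0,T)\times\R^3$, the function $U=e^{\gamma t/2}u$ satisfies
\[
U_{tt}-\Delta U=e^{\gamma t/2}\big(g+\tfrac{\gamma^2}4u-f(u)\big)+\sigma\,dS_{\partial\Omega}.
\]
The free wave in $\R^3$ with data $(0,\varphi_\ell)$ is
\[
\psi(s,y)=\frac{k((s-|y|)/\ell)-k((s+|y|)/\ell)}{\ell|y|},\qquad k(r)=\frac12\int_{|r|}^\infty\rho\varphi(\rho)\,d\rho,
\]
where $k\in C_0^\infty(-1,1)$. We put $\psi=0$ for $s<0$. This kernel is supported in $|s-|y||\le\ell$ and satisfies $|\psi|\le C\ell^{-1}(\ell+s)^{-1}$. By Duhamel's formula, $\ell^{1/2}U(t)*\varphi_\ell(z)$ is the sum of the boundary term
\[
I(z)=\ell^{1/2}\int_\R\int_{\partial\Omega}\psi(s,y-z)\sigma(t-s,y)\,dS_y\,ds,
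\]
a term from the initial data, and a volume integral. We estimate the last two for any $z\in\R^3$, using $|f(u)|\le\lambda|u|+\lambda|u|^5$.

The extended initial data have norm at most $CX_0$ in $H^{5/4}(\R^3)\times H^{1/4}(\R^3)$, and $H^{5/4}\subset L^{12}$. So they contribute at most $C\ell^{1/4}X_0\le C\lambda^{-3}$.

Since $\ell^{1/2}\|\psi\|_{L^2((0,T)\times\R^3)}\le C$, estimate \eqref{flux} shows that $|g|+C\lambda|u|$ contributes at most $C\lambda\ell^{1/2}\le C\lambda^{-3}$.

By H\"older's inequality and \eqref{flux}, the part of $\lambda|u|^5$ with $s>R\ell$ contributes at most
\[
C\lambda\ell^{1/2}\ell^{5/6}\Big(\int_{R\ell}^\infty(\ell s)^{-6}\,\ell s^2\,ds\Big)^{1/6}\le C\lambda R^{-1/2}=C\lambda^{-3}.
\]

For $s\le R\ell$, the Cauchy--Schwarz inequality and \eqref{s-a} give
\[
\int_{|s-|y-z||\le\ell}|u(t-s,y)|^5dy\le C\ell^{1/2}\|u(t-s)\|^{9/2}_{L^6(B(z,s+\ell))}.
\]
Altogether,
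\begin{equation}\label{rep}
\big|\ell^{1/2}U(t)*\varphi_\ell(z)-I(z)\big|\le CN(z)+C\lambda^{-3},
\end{equation}
where
\[
N(z)=\lambda\int_0^{\min\{t,R\ell\}}\|u(t-s)\|^{9/2}_{L^6(B(z,s+\ell))}\frac{ds}{s+\ell}.
\]

\emph{Step 2: a second point.} A direct estimate of $I(x)$ would lose a power of $\log(1/\ell)$, which is too much. We therefore compare $x$ with a nearby point. Let $d=\dist(x,\partial\Omega)$, and let $n$ be the normal at a boundary point nearest to $x$. As $z$ runs over the segment $[x,x+A\ell n]$, the mean of $\|u(t-s)\|^6_{L^6(B(z,r))}$ is at most $Cr/(A\ell)$. Hence some point $z$ of this segment satisfies
\[
b(t,z,\ell)+N(z)\le CA^{-1/6}+C\lambda(R/A)^{3/4}\log\lambda\le C\lambda^{-3}.
\]
Apply \eqref{rep} at $x$ and at $z$. Since $b\ge\eta\ge\lambda^{-6/5}$, the errors can be absorbed, and
\begin{equation}\label{alt}
b\le2|I(x)-I(z)|+CN(x).
\end{equation}

\emph{Step 3: the boundary term.} Let $\Psi(s,y)=\psi(s,y-x)-\psi(s,y-z)$ and $w=(1+\ell|\zeta|)^{-2}$. We claim that
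\begin{equation}\label{ker}
\|\hat\Psi(\zeta)\|^2_{L^2(\partial\Omega)}\le Cw^2\log\lambda.
\end{equation}
For $|y|\ge\ell$ we have $\hat\psi(\zeta,y)=\hat k(\ell\zeta)e^{-i\zeta|y|}/|y|$. For all $y$ we have $|\hat\psi|\le Cw(\ell+|y|)^{-1}$; when $|y|<\ell$, integrate by parts twice in $s$ and use $\psi(0,y)=0$. Put $r=|y-x|$ and $r_1=A(d+A\ell)$. Recall that the area of $\partial\Omega$ inside any ball of radius $\rho$ is at most $C\rho^2$.

If $y\in\partial\Omega$ and $r\le r_1$, then $\ell+|y-x|$ and $\ell+|y-z|$ are at least $\ell+(d-A\ell)_+\ge r_1/(2A^2)$ and at most $2r_1$. Estimate the two terms of $\hat\Psi$ separately. There are $O(\log A)$ dyadic annuli, and each contributes $O(w^2)$ to \eqref{ker}.

If $y\in\partial\Omega$ and $r>r_1$, we use $|(y-x)\cdot n|\le d+Cr^2$, which holds because $\partial\Omega$ is smooth. For $z'\in[x,z]$, the derivative of $|y-z'|$ in the direction $n$ is thus at most $C((d+A\ell)/r+r)$. The radial derivative of $\hat\psi$ at $y-z'$ is at most $Cw/(\ell r)$. Since $|x-z|\le A\ell$,
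\[
|\hat\Psi(\zeta,y)|\le Cwr^{-1}\min\{1,\ r_1/r+Ar\}.
\]
The square of this has integral $O(w^2)$ over $r_1<r\le1/A$, and $O(w^2\log A)$ over $r>1/A$. This proves \eqref{ker}.

Fourier inversion, \eqref{ker} and the Cauchy--Schwarz inequality give
\[
|I(x)-I(z)|^2\le C\ell\log\lambda\Big(\int_\R w\,\|\hat\sigma(\zeta)\|_{L^2(\partial\Omega)}d\zeta\Big)^2\le C\Theta(\ell)\log\lambda.
\]
Also, $\ell\|\Psi\|^2_{L^2(\R\times\partial\Omega)}\le C\log\lambda$ by \eqref{ker}, and $\Psi$ is supported in $|s-|y-x||\le2A\ell$. So $|I(x)-I(z)|^2$ is also at most $C\log\lambda$ times the integral in \eqref{refl}. We fix $C_1$ so that $|I(x)-I(z)|\ge b/4$ implies \eqref{refl}.

\emph{Step 4: conclusion.} The bubble is not reflected, so \eqref{alt} gives $N(x)\ge cb$. Hence, for some $t'$ as in the statement,
\[
\|u(t')\|_{L^6(B')}^{3/2}\ge\Big(\frac{cb}{\lambda\log\lambda}\Big)^{1/3}=\Big(\frac{c\lambda^{2\eb}\eta_1^2b}{\log\lambda}\Big)^{1/3}\ge\lambda^{\eb/2}\min\{b,\eta_1\}.
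\]
This proves \eqref{par1}, and \eqref{s-c} provides the new bubble.
\end{proof}

\begin{lemma}\label{Lanc}
There are $m=m(\eb)$ and $\Gamma\ge\lambda^m$, with $\log\Gamma\le C\eta^{-1}\log\lambda$, such that the following holds for every bubble $(t,x,\ell)$.

{\rm(a)} If $\lambda^m\ell\le\ell_0$, there is a bubble $(t',x',\ell')$ with $0\le t-t'\le\lambda^m\ell$ and $\ell'\le\lambda^m\ell$ which either is reflected, or is tall and has $t'<t$.

{\rm(b)} If the given bubble is tall and $\Gamma\ell\le\ell_0$, there is a tall reflected bubble $(t',x',\ell')$ with $0\le t-t'\le\Gamma\ell$ and $\ell'\le\Gamma\ell$.
\end{lemma}
\begin{proof}
(a) Apply Lemma \ref{Lpar} repeatedly, stopping at a reflected bubble or at a tall one other than the first. Each step multiplies the size by at most $2R$, and multiplies the height of a bubble which is not tall by at least $\lambda^{\eb/3}$. So there are at most $\lceil3/\eb\rceil$ steps, and $m=9\lceil3/\eb\rceil$ will do.

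(b) Let $n=\lceil C_2/\eta\rceil$ with $C_2$ large, $\Gamma=(2R)^n$ and $\rho_k=(2R)^k\ell$. Put $\tau=t+\ell$ and $\mathcal D_s=B(x,\tau-s)$. For $0\le k\le n$, consider the tall bubbles $(t',x',\ell')$ with
\[
t'\le t,\qquad \tau-t'\le\rho_k,\qquad B(x',\ell')\subset\mathcal D_{t'}.
\]
This set contains the given bubble and is compact by \eqref{small}. Choose an element with the least $t'$, and note that $\ell'\le\rho_k\le\Gamma\ell$. If it is reflected, we are done.

Otherwise Lemma \ref{Lpar} gives a time $t_k<t'$ and a ball $B(x',t'+\ell'-t_k)\subset\mathcal D_{t_k}$ containing the ball of a tall bubble at time $t_k$. By the minimality of $t'$ and by \eqref{par1},
\[
\rho_k<\tau-t_k\le\rho_k+R\ell'\le\rho_{k+1},\qquad\|u(t_k)\|^3_{L^6(\mathcal D_{t_k})}\ge\eta.
\]
If this happened for every $k$, Lemma \ref{Lcone} applied to the even $k$ would give $n\eta\le C$. That is false for large $C_2$.
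\end{proof}

\begin{lemma}\label{Lcount}
There is a set $\mathcal T$ of at most $\lambda^{36}$ times such that every reflected bubble $(t,x,\ell)$ satisfies $\dist(t,\mathcal T)\le2\ell$.
\end{lemma}
\begin{proof}
Fix a dyadic number $h\le1$. Among the reflected bubbles with $h/2<\ell\le h$, choose a maximal family $(t_j,x_j,\ell_j)$ with $h$-separated times. To bound its cardinality we may assume that it has at least two members, so that $T\ge h$.

Since $|u_t*\varphi_\ell|\le C\ell^{-3/2}$, we have $b(s,x_j,\ell_j)\ge\eta/2$ for $|s-t_j|\le c\eta h$. Hence each of the disjoint cylinders
\[
\{(s,y):\ s\in[0,T],\ |s-t_j|\le c\eta h,\ |y-x_j|\le h\}
\]
carries an integral of $u^6$ of at least $c\eta^7h$. If a point $(s_0,y_0)$ lies in $\Sigma(t_j,x_j,2Ah)$, then the $j$th cylinder lies in $\Sigma(s_0,y_0,4Ah)$. By \eqref{flux}, no point lies in more than $CA\eta^{-7}$ of the sets $\Sigma(t_j,x_j,2Ah)$.

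By \eqref{refl}, each of these sets carries an integral of $\sigma^2$ of at least $\eta^3$. As $\iint\sigma^2\le C$, the family has at most $CA\eta^{-10}\le C\lambda^{30}$ members. By \eqref{small} and $\log X\le\lambda^4$, at most $C\lambda^4$ values of $h$ occur. Let $\mathcal T$ consist of all the chosen times.
\end{proof}

Let $\ell(t)$ be the least size of a bubble at time $t$, and $\ell(t)=1$ if there is none. The next lemma shows that only bubbles can increase the $\E_1$-norm substantially.

\begin{lemma}\label{Lgap}
For every $T'\le T$,
\[
\max_{[0,T']}\|\xi_u\|_{\E_1}\le C\Big(X_0+\lambda+\int_0^{T'}\ell(t)^{-2}dt\Big).
\]
\end{lemma}
\begin{proof}
The function $v=u-(-\Delta)^{-1}g$ solves $v_{tt}-\Delta v=G:=-\gamma u_t-f(u)$, and $G(t)\in H^1_0$. By \eqref{lam} and the energy estimate in $\E_1$,
\begin{equation}\label{Y}
\max_{[0,T']}\|\xi_u\|_{\E_1}+\int_0^{T'}\|\nabla G\|\,dt\le CY,\qquad Y:=X_0+\lambda\int_0^{T'}(1+\|u\|^4_{L^\infty})\,dt.
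\end{equation}
Choose $q\in(3,4)$ with $(1+2\eb)(4-q)>1$, and $r<\infty$ with $\frac3q+\frac2r\le1$. For dyadic $\mu$, let $P_\mu$ be the spectral projector of the Dirichlet operator $\sqrt{-\Delta}$ onto $[\mu,2\mu)$. Only $\mu\ge c$ occur. On the range of $P_\mu$, elliptic regularity and the Gagliardo--Nirenberg inequality give
\[
|w|_\mu:=\|w\|_{L^\infty}+\mu^{-1}\|\nabla w\|_{L^\infty}\le C\mu^{3/r}\big(\|w\|_{L^r}+\mu^{-2}\|\Delta w\|_{L^r}\big).
\]
For a free Dirichlet wave $w$ with values in this range, Proposition \ref{BSS} applied to $w$ and $\Delta w$ thus yields
\begin{equation}\label{strmu}
\int_0^T|w(s)|_\mu^q\,ds\le C\mu^{q/2-1}\|\xi_w\|_\E^q.
\end{equation}
Let $w^t$ be the free wave with data $P_\mu\xi_v(t)$ at time $t$. Then $\partial_tw^t$ is the free wave with data $(0,P_\mu G(t))$ at time $t$. By H\"older's inequality and \eqref{strmu}, the Lipschitz function $V(t)=\int_t^{T'}|w^t(s)|_\mu^qds$ satisfies
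\[
V'(t)+|P_\mu v(t)|_\mu^q\le C\mu^{q/2-1}\|P_\mu\xi_v(t)\|_\E^{q-1}\|P_\mu G(t)\|.
\]
Integrate in $t$, bound $V(0)$ by \eqref{strmu}, multiply by $\mu^{2-q/2}$, and sum in $\mu$ by the Cauchy--Schwarz inequality. Since $\|\xi_v\|_\E\le C$, estimate \eqref{Y} gives a bound which is linear in $Y$:
\[
\int_0^{T'}W^qdt\le CY,\qquad W(t)^q:=1+\sum_\mu\big(\mu^\nu|P_\mu v(t)|_\mu\big)^q,\qquad\nu=\frac2q-\frac12\in\Big(0,\frac16\Big).
\]
The extensions by zero satisfy $|P_\mu v(x)-P_\mu v(y)|\le2\mu^{-\nu}W\min\{1,\mu|x-y|\}$, and $(-\Delta)^{-1}g\in C^{1/2}$. Hence the $C^\nu(\R^3)$-norm of $u(t)$ is at most $CW(t)$. Comparing $u$ with $u*\varphi_\ell$, we get
\[
\|u(t)\|_{L^\infty}\le\eta\ell^{-1/2}+C\ell^\nu W(t),\qquad0<\ell<\ell(t).
\]
Let $\ell$ increase to $\min\{\ell(t),(\eta/W)^{q/2}\}$. Then $\|u(t)\|^4_{L^\infty}\le C\eta^4\ell(t)^{-2}+C\eta^{4-q}W^q$, and therefore
\[
Y\le X_0+C\lambda+C\lambda\eta^4\int_0^{T'}\ell(t)^{-2}dt+C\lambda\eta^{4-q}Y.
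\]
By the choice of $q$, the last term can be absorbed for large $\lambda$. Also $\lambda\eta^4\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thap}]
Put $\Lambda=\lambda^{2+5\eb}$ and $\ell_1=\ell_0\Gamma^{-2}$. Apply the weak type $(1,1)$ maximal inequality to $s\mapsto\Theta(e^{-s})$. By \eqref{Theta}, there is $\ell_*\in[e^{-\Lambda}\ell_1^2,\ell_1^2]$ such that the maximal function is at most $C/\Lambda$ at $s=-\log\ell_*$. Hence
\[
\Theta(\ell)\le C\Lambda^{-1}\big(1+|\log(\ell/\ell_*)|\big),\qquad\ell>0.
\]
Insert this in \eqref{refl}. Since $C\Lambda^{-1}\log\lambda\,\log\Gamma<\eta_1^2$ and $C\Lambda^{-1}\log^2\lambda<\eta^2$, we obtain:
\begin{itemize}
\item[(i)] no tall reflected bubble has size in $[\ell_*,\Gamma^3\ell_*]$;
\item[(ii)] no reflected bubble has size in $[\lambda^{-m-40}\ell_*,\lambda^m\ell_*]$.
\end{itemize}
Note that $\Gamma^3\ell_*\le\ell_0$.

Let $T_*$ be the first time at which there is a bubble of size at most $\ell_*$, and $T_*=T$ if there is none. By (i) and Lemma \ref{Lanc}(b), no tall bubble with $t<T_*$ has size at most $\Gamma^2\ell_*$. So for a bubble with $t\le T_*$ and $\ell\le\Gamma\ell_*$, Lemma \ref{Lanc}(a) must give a reflected bubble. Lemma \ref{Lcount} then shows that $\dist(t,\mathcal T)\le3\lambda^m\ell$. For any bubble with $\ell\le\ell_1$, the two parts of Lemma \ref{Lanc} give in the same way $\dist(t,\mathcal T)\le4\lambda^m\Gamma\ell$. Consequently,
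\[
\operatorname{meas}\{t<T_*:\ \ell(t)\le h\}\le
\begin{cases}0,&h\le\ell_*,\\ C\lambda^{m+36}h,&h\le\Gamma\ell_*,\\ C\lambda^{m+36}\Gamma h,&h\le\ell_1.\end{cases}
\]
Sum over dyadic $h$ and use $\ell_1^{-2}\le\ell_*^{-1}$. This gives $\int_0^{T_*}\ell(t)^{-2}dt\le C\lambda^{m+36}/\ell_*$. Since also $X_0+\lambda\le1/\ell_*$, Lemma \ref{Lgap} yields
\begin{equation}\label{fin}
\max_{[0,T_*]}\|\xi_u\|_{\E_1}\le C\lambda^{m+36}/\ell_*.
\end{equation}
By \eqref{small}, every bubble with $t\le T_*$ has size at least $\lambda^{-m-40}\ell_*$.

If there were a bubble of size at most $\ell_*$ at time $T_*$, the reflected bubble obtained from it by Lemma \ref{Lanc}(a) would contradict (ii). Hence $T_*=T$. The theorem follows from \eqref{fin}, because
\[
\log(1/\ell_*)\le8\log X_0+24\log\lambda+4\log\Gamma+\Lambda.\qedhere
\]
\end{proof}

\begin{corollary}\label{Cglob}
Let \eqref{F1} and \eqref{F2} hold. Then strong solutions are global, and for every $\kappa>0$,
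\begin{equation}\label{slow}
\log\big(e+\|\xi_u(t)\|_{\E_1}\big)\le Q_\kappa\big(\|\xi_u(0)\|_{\E_1}\big)e^{\kappa t}.
\end{equation}
\end{corollary}
\begin{proof}
We may assume $\alpha\ge1/4$. Choose $\eb$ with $\alpha(2+5\eb)<1$. Since $\|u\|_{L^\infty}\le CX$, Theorem \ref{Thap} applies with $\lambda=C(\log X)^\alpha$ for large $C$. It gives
\[
\log X\le8\log X_0+\tfrac12\log X+C.
\]
Thus $\log X\le16\log X_0+C_T$ on every interval of existence of length at most $T$, and the solution is global. The energy does not increase, so the estimate can be iterated with the same $C_T$. Taking $T$ with $e^{\kappa T}\ge16$ gives \eqref{slow}.
\end{proof}

\section{Asymptotic regularity and attractors}\label{s5}
We first compare energy solutions with strong ones. The next two lemmas use only \eqref{F1}. For an energy solution $u$ and $\xi=(v,v')\in\E_1$, define the relative energy
\[
\Rel(t;\xi)=\tfrac12\|\xi_u(t)-\xi\|_\E^2+\big(F_K(u(t))-F_K(v)-f_K(v)(u(t)-v),1\big)+D(t).
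\]
All three terms are non-negative. We compare $u$ with strong solutions of the Dirichlet problem
\begin{equation}\label{aux}
v_{tt}+\gamma v_t-\Delta v+f(v)=g+L(u-v),\qquad L\in\{0,K\},
\end{equation}
and write $w=u-v$ and $\Rel(t)=\Rel(t;\xi_v(t))$.

\begin{lemma}\label{Lrel}
Let $H(a)\le\rho$, and let $v$ be a strong solution of \eqref{aux} on $[a,b]$ with $\|\xi_v\|_{\E_1}\le\rho$. Then
\begin{equation}\label{rel}
\Rel'+\gamma\|w_t\|^2+\gamma D\le C_\rho\|v_t\|_{L^{12}}\|\nabla w\|^2+(K-L)(w,w_t).
\end{equation}
If $L=0$, then
\begin{equation}\label{ws}
\Rel(t)\le e^{C_\rho(1+t-a)}\Rel(a).
\end{equation}
In particular, an energy solution with data in $\E_1$ coincides with the strong solution as long as the latter exists.
\end{lemma}
\begin{proof}
We have
\[
\Rel=H-E(\xi_v)-(w_t,v_t)-(w,-\Delta v+f(v)-g)+\tfrac K2\|w\|^2.
\]
The function $v_t$ solves the linear damped equation with a source bounded in $L^2$. By \eqref{str}, its norm in $L^4(L^{12})$ on intervals of length at most one is bounded by $C_\rho$. So $v_t$ is an admissible test function for
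\[
w_{tt}+\gamma w_t-\Delta w+Lw+f(u)-f(v)=0.
\]
Use this, \eqref{en} and \eqref{aux} to differentiate $\Rel$. The result is
\[
\Rel'+\gamma\|w_t\|^2+\gamma D\le\big(f(u)-f(v)-f'(v)w,v_t\big)+(K-L)(w,w_t).
\]
By \eqref{F1}, $|f(u)-f(v)-f'(v)w|\le C_\rho(w^2+|w|^{11/2})$. Since $\|\nabla w\|\le C_\rho$, this function has norm at most $C_\rho\|\nabla w\|^2$ in $L^{12/11}$. This proves \eqref{rel}, and Gronwall's lemma gives \eqref{ws}.
\end{proof}

The following construction adapts an argument of Zelik \cite{Z}.

\begin{lemma}\label{Lquiet}
There are positive constants $\delta,\beta,\rho_0,C$ such that, if
\begin{equation}\label{quiet}
H(a)\le H_*,\qquad\int_a^b\|u_t\|^2dt\le\delta,
\end{equation}
then \eqref{aux} with $L=K$ has a strong solution on $[a,b]$ satisfying
\[
\|\xi_v(t)\|_{\E_1}\le\rho_0,\qquad\Rel(t)\le Ce^{-\beta(t-a)}.
\]
\end{lemma}
\begin{proof}
Define the initial data by $-\Delta v(a)+f_K(v(a))=g+Ku(a)$ and $v_t(a)=0$. Then $\theta=v_t$ solves
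\[
\theta_{tt}+\gamma\theta_t-\Delta\theta+f_K'(v)\theta=Ku_t,\qquad\xi_\theta(a)=0.
\]
As long as $\|\xi_\theta\|_\E\le1$, equation \eqref{aux} and estimate \eqref{ell} give $\|\xi_v\|_{\E_1}\le\rho_0$, with $\rho_0$ independent of $\delta$. Multiply the equation for $\theta$ by $\theta_t+\kappa\theta$, with $\kappa$ small. The quantity
\[
\Phi=\tfrac12\|\xi_\theta\|^2_\E+\tfrac12(f_K'(v),\theta^2)+\kappa(\theta,\theta_t)+\tfrac{\kappa\gamma}2\|\theta\|^2
\]
is comparable to $\|\xi_\theta\|_\E^2$ and satisfies
\[
\Phi'+c\Phi\le\tfrac12(f''(v),\theta^3)+C\|u_t\|^2\le C\Phi^{3/2}+C\|u_t\|^2.
\]
For small $\delta$, a continuity argument shows that $v$ exists on $[a,b]$ and $\Phi\le C\delta$. By \eqref{str},
\begin{equation}\label{theta}
\int_a^t\|v_t\|_{L^{12}}\,ds\le C\delta^{1/2}(1+t-a).
\end{equation}

Identity \eqref{vir} and the equations for $u$ and $v$ give
\[
\frac d{dt}\Big[(w_t,w)+\frac\gamma2\|w\|^2\Big]=\|w_t\|^2-\|\nabla w\|^2-(f_K(u)-f_K(v),w).
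\]
By convexity, $(f_K(u)-f_K(v))w\ge F_K(u)-F_K(v)-f_K(v)w$. Adding a small multiple of this identity to \eqref{rel}, we get a quantity $\tilde\Rel$, comparable to $\Rel$, with
\[
\tilde\Rel'+2\beta\tilde\Rel\le C\|v_t\|_{L^{12}}\tilde\Rel.
\]
Here $\beta>0$ is independent of $\delta$, and $\Rel(a)\le C$. Use \eqref{theta} and decrease $\delta$ if necessary.
\end{proof}

Call an interval \emph{quiet} if it satisfies \eqref{quiet}. By \eqref{abs}, the half-line $[t_0,\infty)$ splits into at most $n_0=\lceil H_*/\delta\rceil$ quiet intervals. This number does not depend on the solution.

\begin{proposition}\label{Puni}
Let \eqref{F1} and \eqref{F2} hold. Then strong solutions have an absorbing ball in $\E_1$ and satisfy
\begin{equation}\label{uni}
\|\xi_u(t)\|_{\E_1}\le Q\big(\|\xi_u(0)\|_{\E_1}\big),\qquad t\ge0.
\end{equation}
\end{proposition}
\begin{proof}
Let $[a,b]$ be quiet and $\|\xi_u(a)\|_{\E_1}\le\rho$. We claim that, with $C_*$ independent of $\rho$,
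\begin{equation}\label{one}
\|\xi_u(t)\|_{\E_1}\le Q(\rho)e^{-\beta_0(t-a)}+C_*,\qquad a\le t\le b.
\end{equation}
Take $v$ from Lemma \ref{Lquiet} and put $\lambda(t)=\log(e+\|u(t)\|_{L^\infty})$. By \eqref{slow}, $\lambda(t)\le C_\rho e^{\beta(t-a)}$. The function $v$ is bounded. Considering $|w|\le1$ and $|w|>1$ separately, we get from \eqref{F1} and \eqref{F2}
\[
|f(u)-f(v)|\le C|w|+C\lambda|w|^5,\qquad|f'(u)|\le C+C\lambda w^4.
\]
Recall that $\|w^5\|\le\|w\|^4_{L^{12}}\|w\|_{L^6}$ and $\|\xi_w(t)\|_\E\le Ce^{-\beta(t-a)/2}$. On any interval $I=[t,s]\subset[a,b]$ of length at most one, \eqref{str} therefore gives
\[
\|w\|_{L^4(I;L^{12})}\le Ce^{-\beta(t-a)/2}\big(1+C_\rho e^{\beta(t-a)}\|w\|^4_{L^4(I;L^{12})}\big).
\]
By continuity in $s$, there is $T(\rho)$ such that $\|w\|_{L^4(I;L^{12})}\le2Ce^{-\beta(t-a)/2}$ for $t\ge a':=a+T(\rho)$. Increasing $T(\rho)$, we may assume that $h=\lambda\|w\|_{L^{12}}^4$ has integral at most one over $[a',b]$.

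The function $\theta=u_t$ solves the linear damped equation with the source $-f'(u)\theta$, whose $L^2$-norm is at most $C+Ch\|\xi_\theta\|_\E$. By \eqref{lin} and Gronwall's lemma,
\[
\|\xi_\theta(t)\|_\E\le Ce^{-\beta_0(t-a')}\|\xi_\theta(a')\|_\E+C,\qquad a'\le t\le b.
\]
Moreover, $\|\xi_u\|_{\E_1}\le C(1+\|\xi_\theta\|_\E)$ by \eqref{ell}, and \eqref{slow} bounds the solution up to time $a'$. This proves \eqref{one}.

To obtain \eqref{uni}, use \eqref{slow} on $[0,t_0]$ and then \eqref{one} at most $n_0$ times. Now \eqref{one} holds on all the quiet intervals with one value of $\rho$. Choose $T'$ with $Q(\rho)e^{-\beta_0T'}\le1$. Some $t\le t_0+n_0T'$ lies in one of these intervals at distance at least $T'$ from its left end. At that time $\|\xi_u(t)\|_{\E_1}\le C_*+1$. Applying \eqref{uni} from that time on gives the absorbing ball.
\end{proof}

\begin{proof}[Proof of Theorems \ref{Th1} and \ref{Th2}]
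Assertion 1 of Theorem \ref{Th1} follows from Corollary \ref{Cglob} and Proposition \ref{Puni}. It remains to prove Theorem \ref{Th2}, which contains assertion 2.

\emph{Step 1: a compact positively invariant set.} The proof of \eqref{uni} on an interval $[0,T]$ uses \eqref{F2} only for $|s|\le\|u\|_{L^\infty((0,T)\times\Omega)}$. Let $\rho_1=Q(\rho_0)$, with $Q$ from \eqref{uni}. Choose $M\ge1$ so that $\|\xi_u\|_{\E_1}\le\rho_1$ implies $\|u\|_{L^\infty}\le M/2$, and assume \eqref{F2} for $|s|\le M$ only. By continuity, a strong solution with $\|\xi_u(0)\|_{\E_1}\le\rho_0$ never reaches $\|u(t)\|_{L^\infty}=M$. So it is global and bounded by $\rho_1$ in $\E_1$.

Let $\mathcal B$ be the set of all data whose strong solutions are global and bounded by $\rho_1$ in $\E_1$. It contains the ball of radius $\rho_0$, and the solution operators $S(t)$ map it into itself. Solutions bounded in $\E_1$ depend on their data in a Lipschitz way in $\E$. Thus, if $\xi_n\in\mathcal B$ and $\xi_n\to\xi$ in $\E$, the local strong solution starting at $\xi$ is bounded by $\rho_1$, and so is global. Hence $\mathcal B$ is compact in $\E$. It follows that
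\[
\mathcal A=\bigcap_{t\ge0}S(t)\mathcal B
\]
is compact and strictly invariant, and attracts $\mathcal B$. Uniqueness of energy solutions starting in $\mathcal A$ is part of Lemma \ref{Lrel}.

\emph{Step 2: attraction.} Let $u$ be an energy solution with $E(\xi_u(0))\le E_0$, and let $t>t_0(E_0)$. Split $[t_0,t]$ into $n\le n_0$ consecutive quiet intervals of lengths $L_1,\dots,L_n$, and put $s_j=\sum_{i>j}L_i$. At the end of the $j$th interval, Lemma \ref{Lquiet} gives a point of $\mathcal B$ with relative energy at most $Ce^{-\beta L_j}$. Follow its trajectory up to time $t$. By \eqref{ws},
\[
\inf_{\xi\in\mathcal B}\Rel(t;\xi)\le Ce^{-\beta L_j+C_3s_j},\qquad j=1,\dots,n.
\]
Fix $N\ge2$ with $\beta(N-1)\ge2C_3$. Let $j$ be the first index with $s_j\le s_{j-1}/N$; it exists because $s_n=0$. Then $C_3s_j\le\beta L_j/2$ and $L_j\ge s_{j-1}/2\ge N^{-n_0}(t-t_0)/2$. Hence, with constants independent of $u$,
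\begin{equation}\label{exp}
\inf_{\xi\in\mathcal B}\Rel(t;\xi)\le Ce^{-c(t-t_0)}.
\end{equation}
For fixed $T$, apply \eqref{exp} at time $t-T$ and then \eqref{ws}. This gives
\[
\dist_\E(\xi_u(t),\mathcal A)\le C_Te^{-c(t-T-t_0)/2}+\sup_{\xi\in\mathcal B}\dist_\E(S(T)\xi,\mathcal A).
\]
Let first $t\to\infty$ and then $T\to\infty$.

\emph{Step 3: dimension.} Two trajectories in $\mathcal B$ satisfy $\|f(u_1)-f(u_2)\|_{H^1_0}\le C\|u_1-u_2\|_{H^1_0}$. By Duhamel's formula and \eqref{lin}, for large $T$ the difference $S(T)\xi_1-S(T)\xi_2$ is a sum of two terms. The first has $\E$-norm at most $\frac18\|\xi_1-\xi_2\|_\E$, and the second has $\E_1$-norm at most $C\|\xi_1-\xi_2\|_\E$. Since $\E_1$ is compactly embedded in $\E$, this smoothing property implies that the compact invariant set $\mathcal A$ has finite fractal dimension \cite{EMZ}.

\emph{Step 4: powers.} For $5\le p\le11/2$, the function $f(s)=|s|^{p-1}s$ satisfies \eqref{F1} with $K=25$. Take $M$ corresponding to $K=25$ and $\alpha=0$. Then \eqref{F2} holds for $|s|\le M$ as soon as $M^{p-5}\le4$.
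\end{proof}

\begin{remark}\label{Rem}
The restriction $\alpha<1/2$ comes from the exponent $2$ in Theorem \ref{Thap}, and we have no reason to think it sharp. Up to factors $\lambda^{O(\eb)}$, our estimates allow a chain of tall bubbles to cross $\lambda$ dyadic scales, and allow the boundary to start new chains at $\lambda$ scales. Independently, the condition $q>3$ in Proposition \ref{BSS} forces $\eta<\lambda^{-1}$, and reflected bubbles of that height may occupy $\lambda^2$ scales. To reach $\alpha=1$ by this method, both counts would have to be improved.

For the powers in Theorem \ref{Th2}, we do not show that every strong solution is global, nor that $\eb_0$ can be chosen independently of $\gamma$ and $g$. In both theorems, uniqueness of energy solutions with data outside $\E_1$ is not established. Estimate \eqref{exp} shows that every such solution, unique or not, approaches a set of global strong solutions exponentially fast, and that its energy defect decays exponentially.
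\end{remark}

\begin{thebibliography}{99}
\bibitem{BV} A. Babin and M. Vishik, \emph{Attractors of Evolution Equations}, North-Holland, 1992.
\bibitem{BG} H. Bahouri and P. G\'erard, High frequency approximation of solutions to critical nonlinear wave equations, \emph{Amer. J. Math.} 121 (1999), 131--175.
\bibitem{BSS} M. Blair, H. Smith and C. Sogge, Strichartz estimates for the wave equation on manifolds with boundary, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 26 (2009), 1817--1829.
\bibitem{BD} A. Bulut and B. Dodson, Global well-posedness for the logarithmically energy-supercritical nonlinear wave equation with partial symmetry, arXiv:1807.06585.
\bibitem{BLP} N. Burq, G. Lebeau and F. Planchon, Global existence for energy critical waves in 3-D domains, \emph{J. Amer. Math. Soc.} 21 (2008), 831--845.
\bibitem{CH} M. Colombo and S. Haffter, Global regularity for the nonlinear wave equation with slightly supercritical power, \emph{Anal. PDE} 16 (2023), 613--642.
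\bibitem{EMZ} M. Efendiev, A. Miranville and S. Zelik, Exponential attractors for a nonlinear reaction-diffusion system in $\R^3$, \emph{C. R. Acad. Sci. Paris S\'er. I} 330 (2000), 713--718.
\bibitem{Gr} M. Grillakis, Regularity and asymptotic behaviour of the wave equation with a critical nonlinearity, \emph{Ann. of Math.} 132 (1990), 485--509.
\bibitem{He} L. Hedberg, On certain convolution inequalities, \emph{Proc. Amer. Math. Soc.} 36 (1972), 505--510.
\bibitem{KSZ} V. Kalantarov, A. Savostianov and S. Zelik, Attractors for damped quintic wave equations in bounded domains, \emph{Ann. Henri Poincar\'e} 17 (2016), 2555--2584; arXiv:1309.6272.
\bibitem{LL} D. Lafontaine and C. Laurent, On scattering and profile decomposition for critical nonlinear waves outside weakly trapping obstacles, arXiv:2604.15947.
\bibitem{LMZ} C. Liu, F. Meng and C. Zhang, A strong global attractor for a wave equation with nonlinear damping and supercubic nonlinearity, arXiv:2612.20581.
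\bibitem{MSSZ} X. Mei, A. Savostianov, C. Sun and S. Zelik, Infinite energy solutions for weakly damped quintic wave equations in $\R^3$, arXiv:2004.11864.
\bibitem{Roy} T. Roy, Global existence of smooth solutions of a 3D log-log energy-supercritical wave equation, \emph{Anal. PDE} 2 (2009), 261--280.
\bibitem{SZ} A. Savostianov and S. Zelik, Uniform attractors for measure-driven quintic wave equation with periodic boundary conditions, arXiv:1810.03149.
\bibitem{SS} J. Shatah and M. Struwe, Regularity results for nonlinear wave equations, \emph{Ann. of Math.} 138 (1993), 503--518.
\bibitem{Sh} H.-W. Shih, Some results on scattering for log-subcritical and log-supercritical nonlinear wave equations, \emph{Anal. PDE} 6 (2013), 1--24.
\bibitem{St1} M. Struwe, Globally regular solutions to the $u^5$ Klein--Gordon equation, \emph{Ann. Scuola Norm. Sup. Pisa} 15 (1988), 495--513.
\bibitem{St2} M. Struwe, On uniqueness and stability for supercritical nonlinear wave and Schr\"odinger equations, \emph{Int. Math. Res. Not.} (2006), Art. ID 76737.
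\bibitem{T1} T. Tao, Spacetime bounds for the energy-critical nonlinear wave equation in three spatial dimensions, \emph{Dyn. Partial Differ. Equ.} 3 (2006), 93--110.
\bibitem{T2} T. Tao, Global regularity for a logarithmically supercritical defocusing nonlinear wave equation for spherically symmetric data, \emph{J. Hyperbolic Differ. Equ.} 4 (2007), 259--265.
\bibitem{YTZ} S. Yan, Z. Tang and C. Zhong, Strong attractors for weakly damped quintic wave equation in bounded domains, \emph{J. Math. Anal. Appl.} 519 (2023); arXiv:2206.03158.
\bibitem{Z} S. Zelik, Asymptotic regularity of solutions of singularly perturbed damped wave equations with supercritical nonlinearities, \emph{Discrete Contin. Dyn. Syst.} 11 (2004), 351--392.
\end{thebibliography}
\end{document}
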